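\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{lm}{Lemma}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lmA}{Lemma}
\renewcommand{\thelmA}{\Roman{lmA}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\HDS}{\mathcal{HDS}}
\newcommand{\e}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}

\title{Hyperbolic Dehn surgery space need not be star-like}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that the hyperbolic Dehn surgery space of a one-cusped hyperbolic 3-manifold need not be star-like with respect to the rays from infinity. This disproves a conjecture of Cooper, Hodgson and Kerckhoff. Second, we show that the space of hyperbolic structures with Dehn surgery singularities on such a manifold can be disconnected, and that the component of a smooth Dehn filling can be arbitrarily small. Both results come from a blow-up of a character variety at a configuration whose singular locus lies in a totally geodesic surface.
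\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper has two aims. The first is to study the global shape of Thurston's hyperbolic Dehn surgery space. The complete structure on a one-cusped hyperbolic 3-manifold deforms to incomplete ones. Each of these has a \emph{Dehn surgery coefficient} in $\R^2$, and Thurston~\cite{Thu} proved that the coefficients fill a neighborhood of infinity. Much less is known about the rest of the set of coefficients.

Cooper--Hodgson--Kerckhoff~\cite[Chapter 5]{CHK} conjectured that this set is star-like: together with a point it contains the ray from that point to infinity. On a rational ray this says that if a knot is the singular locus of a hyperbolic cone-manifold with some cone-angle, then it is so for every smaller cone-angle. A related question, see Purcell~\cite[Chapter 6]{Pur}, asks whether the structures form a connected space, and in particular whether the complete structure can always be deformed to that of a hyperbolic Dehn filling. We disprove the conjecture. We also answer the question in the negative, even when the core of the filling is a geodesic.

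The second aim is to bring to this subject a method from Lorentzian geometry. In his work on polyhedral surfaces in anti-de Sitter spacetimes, Prosanov~\cite{Pro} blows up a deformation space at a degenerate configuration. A geometric transition turns the problem on the boundary of the blow-up into a tractable one, and a properness lemma gives global conclusions. We follow this scheme. In our case the limiting problem is a system of four linear inequalities in the plane.

\subsection{Statement of the results}

The universal cover of the complement of an oriented line in $\HH^3$ has cylindrical coordinates $r>0$ and $\omega=\zeta+i\theta\in\C$, in which the metric is
\[dr^2+\cosh^2r\,d\zeta^2+\sinh^2r\,d\theta^2.\]
Let $X$ be a compact oriented 3-manifold bounded by a torus. A \emph{Dehn surgery structure} on $X$ is a hyperbolic metric on the interior of $X$ whose end is either a cusp or a \emph{tube} $\{r<R\}/\Lambda$, where $\Lambda\subset\C$ is a lattice acting by translations in $\omega$. Let $\DD(X)$ be the set of these structures up to isotopy. Cutting off the end along a horospherical torus or a level of $r$ gives a metric on $X$ with \emph{tubular boundary} in the sense of~\cite{HK3}. We give $\DD(X)$ the quotient of the $C^\infty$-topology on such metrics.

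For a tube, the identification $H_1(\pt X;\Z)\cong\Lambda$ extends to the \emph{complex length} $\LL:H_1(\pt X;\R)\to\C$, a real isomorphism defined up to sign. The \emph{coefficient} of the structure is $\pm\LL^{-1}(2\pi i)$. The coefficient of a cusp is $\infty$. The \emph{hyperbolic Dehn surgery space}
\[\HDS(X)\subset H_1(\pt X;\R)\cup\{\infty\}\]
is the set of all coefficients. It is \emph{star-like} if it is mapped into itself by multiplication by every real number $\geq1$.

Suppose that $X$ is the exterior of a knot $K\subset M$ with meridian $\mu$. Then the structures with coefficient $(2\pi/\alpha)\mu$ are the hyperbolic cone-metrics on $M$ with cone-angle $\alpha$ along $K$. For $\alpha=2\pi$ these are the smooth hyperbolic metrics in which $K$ is a geodesic.

\begin{thmA}\label{A}
For every $\e>0$ there exist a closed hyperbolic 3-manifold $M$, a knot $K\subset M$ with hyperbolic complement and $\alpha\in(2\pi,2\pi+\e)$ such that $(M,K)$ has a hyperbolic cone-metric with cone-angle $\alpha$, but none with cone-angle $2\pi$. Thus for the exterior $X$ of $K$ the set $\HDS(X)$ contains $(2\pi/\alpha)\mu$ but not $\mu$, and is not star-like.
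\end{thmA}

\begin{thmA}\label{B}
For every $\e>0$ there exist a closed hyperbolic 3-manifold $M$ and a simple closed geodesic $K\subset M$, with exterior $X$, such that the following holds. Every structure in the connected component of $\DD(X)$ containing the metric of $M$ is incomplete, satisfies $|\LL(\mu)-2\pi i|<\e$ for one of the signs of $\LL$, and has no embedded tube of radius $\e$ at its end. In particular, $\DD(X)$ is disconnected, and no path of Dehn surgery structures joins $M$ to the complete structure on $M\setminus K$.
\end{thmA}

Theorem~\ref{B} concerns the space of structures. We do not prove that the set of coefficients $\HDS(X)$ is disconnected, because we cannot exclude that structures from other components have the same coefficients. Theorem~\ref{A} needs no such reservation.

\subsection{Proof ideas}

Let $N$ be a three-cusped hyperbolic 3-manifold containing a totally geodesic thrice-punctured sphere $P$. We take a closed geodesic $\gamma\subset P$ with four double points and resolve them, with signs $s_1,\dots,s_4$, to get a knot $K$. Three of the double points are the vertices of a small triangle, and each side of this triangle passes over the next one.

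The manifold $N$ itself is a degenerate structure on $N\setminus K$, in which the cone-angle is $2\pi$ and the singular locus crosses itself. The nearby characters have coordinates $(u,t)\in\C\times\C^3$, where $2\pi i+u$ is the complex length of the meridian of $K$ and $t$ describes the cusps. The $j$-th double point gives a holomorphic function $\chi_j(u,t)$, the hyperbolic cosine of the complex distance between the two strands. We show that a character is realized by a structure when $s_j\Im\chi_j>0$ for all $j$.

The functions $\chi_j$ are real at real points. Magnifying their imaginary parts corresponds to the transition from hyperbolic to co-Minkowski (half-pipe) geometry along $P$. The limits record the differences of heights of the strands, and these depend linearly on the data.

For each $W\in\R^3$ we construct closed Dehn fillings $M_n$ of $N$ adapted to this transition. Let $X_n$ be the exterior of $K$ in $M_n$. We parameterize characters of $X_n$ by maps $y_n:(\xi,\eta)\mapsto(u,t)$, where $\xi$ is proportional to $n\Re u$ and $\eta$ to $n^5\Im u$. There are two main lemmas.

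\begin{lmA}\label{I}
The functions $41472\,n^5s_j\Im\chi_j\circ y_n$ converge, uniformly on compact subsets of $\R^2$, to the affine functions $h_j$ given by~\eqref{h}. The set $\{h_1,\dots,h_4\geq0\}$ is compact.
\end{lmA}

Fix a closed disk $Q\subset\R^2$ whose interior contains this set and the origin. Let $U_n\subset Q$ be the set where all $s_j\Im\chi_j\circ y_n$ are positive. The realization of characters gives a map $\sigma_n:U_n\to\DD(X_n)$.

\begin{lmA}\label{II}
For all large $n$ the set $\sigma_n(U_n)$ is open and closed in $\DD(X_n)$.
\end{lmA}

The vector $W$ moves the limiting polygon. If the polygon contains the origin, we get Theorem~\ref{B}. For Theorem~\ref{A} we move it slightly off the origin, towards the cone-angles greater than $2\pi$, and exclude the angle $2\pi$ by Mostow rigidity and a linking number.

In Section~\ref{sec:blowup} we construct the blow-up and prove Lemma~\ref{I}. In Section~\ref{sec:proof} we deduce the theorems from the main lemmas. Lemma~\ref{II} is proved in Section~\ref{sec:proper}. Appendix~\ref{app} computes the derivatives of the $\chi_j$; the computation is exact and can be checked by hand.

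\subsection{Context}

Hodgson--Kerckhoff~\cite{HK1} proved that hyperbolic cone-manifolds singular along a link are locally parameterized by their cone-angles when these are at most $2\pi$. Kojima~\cite{Koj} showed that cone-angles at most $\pi$ can always be decreased to zero. Hodgson--Kerckhoff~\cite{HK2} and Futer--Purcell--Schleimer~\cite{FPS} obtained the same conclusion from the angle $2\pi$ for short geodesics. In~\cite{HK3} Hodgson--Kerckhoff proved that $\HDS(X)$ contains every coefficient of normalized length greater than $7.5832$. These results are the main evidence for the conjecture.

In the other direction, Izmestiev~\cite{Izm} constructed infinitesimally flexible cone-manifolds with cone-angles greater than $2\pi$. The work closest to ours is that of Yoshida~\cite{Yos}. For a four-component link in the thickened torus he found a family of cone-metrics in which one cone-angle decreases, the others stay fixed, and two components collide. Collisions are also the obstruction here. However, the degeneration of one family implies neither of our theorems. For Theorem~\ref{A} one has to exclude all structures with a given coefficient. For Theorem~\ref{B} one has to block all directions at once, including those in which the singularity is not conical.

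As we said, the plan of the proof is taken from Prosanov~\cite{Pro}, who credits the blow-ups at the Fuchsian locus of Bonahon~\cite{Bon} and Bonsante--Schlenker~\cite{BS}. We use none of the theorems of these papers. Degenerations at the boundary of Dehn surgery space were studied by Hodgson~\cite{Hod}, and the transition to half-pipe geometry is due to Danciger~\cite{Dan}. Long Dehn fillings were used to produce nearly self-intersecting geodesic arcs by Burton--Purcell~\cite{BuP}.

\section{Notation}

We list the objects that are used in several sections.
\begin{itemize}
\item $N$ is a complete oriented hyperbolic 3-manifold of finite volume with three cusps, and $\bar N$ is $N$ with small horospherical cusp neighborhoods removed;
\item $P\subset N$ is an embedded totally geodesic thrice-punctured sphere with one puncture in each cusp;
\item $(m_i,l_i)$, $i=1,2,3$, are bases of the peripheral groups, with $m_i$ parallel to a puncture of $P$;
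\item $\gamma\subset P$ is a closed geodesic with double points $o_1,\dots,o_4$;
\item $K_s$, $s\in\{\pm1\}^4$, are its resolutions, with meridian $\mu$ and a longitude $\lambda$;
\item $\rho_y$ is a representation of $\pi_1(\bar N\setminus K_s)$ with coordinates $y=(u,t)$;
\item $\chi_j$ are the crossing functions and $\tau_i$ are the shapes of the cusps;
\item $M_n$ are Dehn fillings of $N$, and $X_n$ is the exterior of the knot in $M_n$.
\end{itemize}

For $N$ one can take the complement of the alternating chain link with three components, which is hyperbolic~\cite[Chapter 6]{Thu}. One component bounds a disk that meets each of the other two once. This thrice-punctured sphere is incompressible, since its essential simple closed curves are peripheral. By Adams~\cite{Ada} it is isotopic to a totally geodesic one.

\section{Construction of the blow-up}\label{sec:blowup}

\subsection{Lines, cusps and known results}

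We identify $\mathfrak{sl}(2,\C)$ with the vector fields $F=(F_2z^2+F_1z+F_0)\pt_z$. We write $F=(F_2,F_1,F_0)$ and use the invariant form
\[\la F,G\ra=F_1G_1-2F_2G_0-2F_0G_2.\]
An oriented line $L\subset\HH^3$ determines the unit infinitesimal translation $k_L$ along it. We have $\la k_L,k_L\ra=1$, and $\exp(wk_L)$ has complex length $w$. For two lines at distance $\delta$, with angle $\varphi$ around their common perpendicular,
\begin{equation}\label{dist}
\la k_L,k_{L'}\ra=\cosh(\delta+i\varphi),\qquad \Im\la k_L,k_{L'}\ra=\sinh\delta\,\sin\varphi.
\end{equation}
So two lines close to a transversely intersecting pair are disjoint exactly when this imaginary part is non-zero. Its sign tells on which side one line passes the other. We call it the \emph{sign} of the pair.

Let $\rho$ be a representation of $\la m_i,l_i\ra$ close to the holonomy of $N$. Then $\rho(m_i)=\exp Y_i$ with $Y_i$ close to a non-zero nilpotent element. By commutativity $\rho(l_i)=\exp(\tau_iY_i)$ with $\tau_i$ close to the shape $\tau_i^0$ of the cusp. Put $t_i:=\la Y_i,Y_i\ra$. The functions $t_i$ and $\tau_i$ are holomorphic and invariant under conjugation, and
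\[\tr\rho(m_i)=\pm2\cosh(\sqrt{t_i}/2).\]
We choose $l_i$ so that $\beta_i:=\Im\tau^0_i>0$. For coprime integers $p_i,q_i$ the \emph{filling equations} are
\begin{equation}\label{fill}
t_i\,(p_i+q_i\tau_i)^2=-4\pi^2,\qquad i=1,2,3.
\end{equation}

Besides Mostow rigidity, we use the following known facts. In (F1) and (F3), $Y$ is a compact oriented 3-manifold bounded by $k$ tori.
\begin{itemize}
\item[(F1)] Suppose that $\rho:\pi_1Y\to{\rm SL}(2,\C)$ is irreducible and sends no boundary group into $\{\pm1\}$. Then the character variety has dimension at least $k$ at $\rho$. See~\cite[Theorem 5.6]{Thu}, \cite[Proposition 3.2.1]{CS}. We also recall that the holonomy of $N$ lifts to ${\rm SL}(2,\C)$.
\item[(F2)] A class in $H^1(\pi_1N;\mathfrak{sl}(2,\C))$ along which the traces of $m_1,m_2,m_3$ are stationary is zero. See~\cite[Section 8.8]{Kap}.
\item[(F3)] Consider a holomorphic family of representations of $\pi_1Y$ in which all boundary groups are diagonalizable and non-trivial. Let $w_i,w_i'$ be the complex lengths of a positively oriented basis of the $i$-th torus. Then $\sum dw_i\wedge dw'_i=0$. This is the vanishing of the cup product on the image of $H^1(Y)$ in $H^1(\pt Y)$, with adjoint coefficients. See~\cite{NZ,Hod}.
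\item[(F4)] Suppose that a hyperbolic metric on a fixed collar of $\pt\bar N$ is sufficiently $C^\infty$-close to that of $N$, and that its holonomy satisfies~\eqref{fill}. Then it extends to a smooth hyperbolic metric on the solid tori attached along the slopes $p_im_i+q_il_i$, continuously in the data. See~\cite[Section 5.8]{Thu}, \cite[Appendix B]{BP}.
\item[(F5)] The holonomy map from $\DD(X)$ to the character variety is continuous, and it is injective near each incomplete structure. This is the Ehresmann--Thurston principle. See~\cite[Section 1.7]{CEG}, \cite[Chapter 5]{CHK}.
\item[(F6)] If $\DD(X)$ is non-empty, then it contains a complete structure. See~\cite[Lemma 3.8]{HK2} and~\cite[Section 1]{HK3}.
\end{itemize}

\subsection{The geodesic and its resolutions}\label{sec:geod}

Identify the universal cover of $P$ with the upper half-plane so that $\pi_1P$ is generated by
\[a=\begin{pmatrix}1&4\\0&1\end{pmatrix},\qquad
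b=\begin{pmatrix}2&1\\-1&0\end{pmatrix},\qquad
c=\begin{pmatrix}0&1\\-1&2\end{pmatrix},\qquad abc=-1.\]
These elements fix $\infty$, $-1$, $1$ and represent $m_1,m_2,m_3$. The region
\[\Omega:=\{z:|z-2k|>1\text{ for all }k\in\Z\}\]
is made of ideal triangles, and $\Omega/\la a\ra$ embeds in $P$.

For $m\in4\Z$ let $C_m$ be the line $|z-m|^2=18$, oriented to the right. Let $D_m$ be the line $|z-m|^2=9/2$, oriented to the left. We define $\gamma$ as the closed geodesic of
\[g:=-a^2cb=\begin{pmatrix}33&8\\4&1\end{pmatrix},\]
whose axis is $C_4$. The removed cusp neighborhoods are taken small enough to be far from $\gamma$.

\begin{lm}
The geodesic $\gamma$ has exactly four multiple points. They are transverse double points, represented by
\[o_1=C_4\cap C_{-4},\qquad o_2=D_0\cap C_4,\qquad o_3=C_{-4}\cap D_0,\qquad o_4=C_0\cap C_4.\]
\end{lm}

\begin{proof}
The arc $C_m\cap\Omega$ is given by $|\Re z-m|<33/8$, and the arc $D_m\cap\Omega$ by $|\Re z-m|<15/8$. The element $c^{-1}a^{-2}$ sends $C_4$ to $D_0$, and sends the end of $C_4\cap\Omega$ to the beginning of $D_0\cap\Omega$. The element $b^{-1}$ sends $D_0$ to $C_4$, and sends the end of $D_0\cap\Omega$ to the beginning of $C_4\cap\Omega$. So $\gamma$ consists of these two arcs, whose two junctions lie on different ideal edges of $P$.

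The multiple points therefore come from the intersections of the arcs $C_m\cap\Omega$ and $D_m\cap\Omega$. Up to powers of $a$ these are the four listed points. Their real parts are $0$, $5/16$, $-5/16$ and $2$, so they are distinct in $P$.
\end{proof}

For $s\in\{\pm1\}^4$ let $K_s$ be the oriented knot obtained by pushing the two branches of $\gamma$ at each $o_j$ apart, normally to $P$, so that they form a pair of sign $s_j$. We orient its meridian $\mu$ in the direction of increasing $\theta$.

\subsection{The space of characters}

Fix $s$. Let $\rho_0:\pi_1(\bar N\setminus K_s)\to\pi_1N\to{\rm PSL}(2,\C)$ be induced by the holonomy of $N$. For $\rho$ near $\rho_0$ the element $\rho(\lambda)$ is loxodromic. Denote its axis by $L$ and its complex length by $v$. Since $\rho(\mu)$ commutes with it and is close to the identity,
\begin{equation}\label{mu}
\rho(\mu)=\exp(uk_L)
\end{equation}
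for a unique small $u$, which depends holomorphically on $\rho$.

\begin{lm}\label{chart}
The character variety is smooth at $\rho_0$, and $y=(u,t_1,t_2,t_3)$ are local coordinates.
\end{lm}

\begin{proof}
The representation $\rho_0$ is irreducible and has trivial centralizer, so the Zariski tangent space embeds in the first cohomology. Take a tangent cocycle on which $du$ and all $dt_i$ vanish. By~\eqref{mu} it vanishes on $\mu$. As $\rho_0(\mu)=1$, it descends to $\pi_1N$, and by (F2) it is a coboundary. Hence $dy$ is injective on the Zariski tangent space. By (F1) the dimension is at least four, and the lemma follows.
\end{proof}

We choose representatives $\rho_y$ depending holomorphically on $y$ in a small polydisk. Join the two strands of $K_s$ near $o_j$ by a short segment normal to $P$. Its two halves determine two conjugates of $\lambda$. Let $L_j(y)$ and $L_j'(y)$ be the oriented axes of their images under $\rho_y$. The \emph{crossing function}
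\[\chi_j(y):=\la k_{L_j(y)},k_{L'_j(y)}\ra\]
is holomorphic, and $\chi_j(0)\in(-1,1)$. For $u=0$ the representation factors through $\pi_1N$, so $\chi_j(0,t)$ and $\tau_i(0,t)$ do not depend on $s$.

\begin{lm}\label{real}
The functions $\chi_j$ are real at real points $y$ near $0$. Consequently,
\[\Im\chi_j(y)=d\chi_j(0)(\Im y)+O(|y|\,|\Im y|).\]
\end{lm}

\begin{proof}
Let $X_P$ be the complement of $K_s$ in a product neighborhood of $P\cap\bar N$. The functions $u$, $t_i$ and $\chi_j$ are already defined on the character variety of $X_P$, near the restriction of $\rho_0$. The traces of $a,b,c$ are coordinates on the character variety of the free group $\pi_1P$. So the argument of Lemma~\ref{chart}, with $\pi_1P$ in place of $\pi_1N$, shows that $dy$ is injective on the Zariski tangent space for $X_P$. Thus nearby characters of $X_P$ are determined by $y$.

The restriction of $\rho_0$ to $X_P$ is real, and complex conjugation of representations conjugates $y$ and $\chi_j$. If $y$ is real, the restricted character is therefore fixed by conjugation, and $\chi_j(y)$ is real. The estimate follows by integrating $d\chi_j$ from $\Re y$ to $y$.
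\end{proof}

\begin{lm}\label{shape}
Put $(d_1,d_2,d_3):=(33,16,16)$. There is a real $\kappa\neq0$ such that $\pt_u\tau_i(0)=\kappa d_i$ for all $i$.
\end{lm}

\begin{proof}
Where all $t_i\neq0$, the complex lengths of $m_i$ and $l_i$ are $w_i=\sqrt{t_i}$ and $\tau_iw_i$. The three bases $(m_i,l_i)$ have the same orientation. Hence (F3) gives
\[\tfrac12\sum_i dt_i\wedge d\tau_i=\pm\,du\wedge dv.\]
By continuity this holds at $0$. Comparing the coefficients of $dt_i\wedge du$, we get $\pt_u\tau_i=\mp2\,\pt_{t_i}v$, with a sign independent of $i$. For $u=0$ we have $2\cosh(v/2)=\tr g$. By Appendix~\ref{app:t}, at $0$ this trace equals $34$ and its $t_i$-derivative is $d_i/4$.
\end{proof}

The next lemma is proved in Appendix~\ref{app}.

\begin{lm}\label{der}
Let $s=(1,1,1,-1)$. There is a real $\nu\neq0$ such that for $\chi=(\chi_1,\dots,\chi_4)$ we have
\[41472\,d\chi(0)=A\,dt+\nu B\,du,\]
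where
\[A=\begin{pmatrix}3648&-1024&-1024\\-3759&2816&-1792\\-3759&-1792&2816\\5520&-256&-256\end{pmatrix},\qquad
B=\begin{pmatrix}512\\-2551\\-2551\\3152\end{pmatrix}.\]
\end{lm}

\subsection{Realization of characters}

The Ehresmann--Thurston principle does not apply directly at $\rho_0$, where the singular locus crosses itself. We need an explicit model of a crossing. It has to work when the distance between the strands is much smaller than $|u|$.

\begin{lm}\label{realize}
Fix any $s$. Let $y=(u,t)$ be sufficiently close to $0$ and satisfy $s_j\Im\chi_j(y)>0$ for all $j$. Then $\bar N\setminus K_s$ has a hyperbolic metric with holonomy $\rho_y$, depending continuously on $y$, such that:\\
(1) its end along $K_s$ is a tube with $\LL(\mu)=2\pi i+u$;\\
(2) on a collar of $\pt\bar N$ it converges smoothly to the metric of $N$ as $y\to0$;\\
(3) for each $j$ there is an arc from the end to itself, not homotopic into the end, whose length is the distance $\delta_j(y)$ between $L_j(y)$ and $L_j'(y)$.
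\end{lm}

\begin{proof}
\emph{The model.} Fix a smooth function $\psi:\R\to\R$ that vanishes on $[-3\pi/4,3\pi/4]$ and satisfies $\psi(\theta+2\pi)=\psi(\theta)+1$. Let $L,L'$ be oriented lines at positive distance. Take cylindrical coordinates around $L$ in which the common perpendicular has $\theta=0$, and let $S$ be the wedge $|\theta-\pi|\leq\pi/4$. Define the wedge $S'$ around $L'$ in the same way. The plane that bisects the common perpendicular orthogonally separates $S$ from $S'$.

On $S\setminus L$ replace the metric by its pull-back under
\begin{equation}\label{wedge}
(r,\omega)\mapsto(r,\omega+u\psi(\theta)),
\end{equation}
and do the same on $S'\setminus L'$. The map~\eqref{wedge} is a local diffeomorphism as soon as $|u|\max|\psi'|<1$. This condition does not involve the distance between the lines. We obtain a smooth hyperbolic metric on $\HH^3\setminus(L\cup L')$. The fundamental group is freely generated by two meridians based at the midpoint of the common perpendicular, and their holonomies are $\exp(uk_L)$ and $\exp(uk_{L'})$.

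\emph{The balls.} Take small disjoint closed balls $\mathcal B_j$ centered at $o_j$, each meeting $\gamma$ in two diameters. Outside the concentric balls of half the radius, $\gamma$ consists of eight segments. Surround them by disjoint thin cylinders. These meet each $\mathcal B_j$ in four \emph{end pieces}.

Identify $\mathcal B_j$ with a ball in $\HH^3$ so that the diameters lie on $L_j(0)$ and $L'_j(0)$. As $y\to0$, the wedges of the pair $L_j(y),L_j'(y)$ converge to wedges whose middle half-planes are orthogonal to $P$. We take the cylinders so thin that the end pieces around each diameter are at positive distance from the limiting wedge of the other diameter.

Choose isometries $I,I'$, tending to the identity as $y\to0$, that send $L_j(0),L_j'(0)$ to $L_j(y),L'_j(y)$ respectively. Choose an embedding $\Psi_j:\mathcal B_j\to\HH^3$, tending smoothly to the inclusion, that equals $I$ on the end pieces around the first diameter and $I'$ on the other two. Let $K(y)$ be the knot that coincides with $\gamma$ outside the balls and with $\Psi_j^{-1}(L_j(y)\cup L_j'(y))$ in $\mathcal B_j$.

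By the hypothesis on the signs, $K(y)$ is isotopic to $K_s$ inside the balls. The isotopy can be chosen continuously in $y$: first move the two arcs further apart, normally to $P$, and then straighten them. We use it to identify the two complements. On $\mathcal B_j\setminus K(y)$ we pull back the model by $\Psi_j$. By~\eqref{mu} its holonomy is the restriction of $\rho_y$. This defines a $\rho_y$-equivariant developing map over the balls.

\emph{The cylinders.} Consider a lift of a cylinder with its core removed. It determines a conjugate of $\lambda$, and hence an axis for $\rho_y$. The developing map is already defined on the two end pieces. In cylindrical coordinates around this axis it has there the forms
\[(r,\omega)\mapsto(r,\omega+\phi_1(\theta)),\qquad(r,\omega)\mapsto(r,\omega+\phi_2(\theta)),\]
where $\phi_k(\theta+2\pi)=\phi_k(\theta)+u$. Both maps converge to the developing map of $N$ as $y\to0$. So we may assume that $\phi_1,\phi_2\to0$ smoothly on compact sets. Interpolate between $\phi_1$ and $\phi_2$ with a fixed cut-off function of $\zeta$. For small $y$ this extends the developing map over the cylinder, as an equivariant local diffeomorphism preserving $r$.

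\emph{The rest of the manifold.} Remove from $\bar N$ a fixed smaller open neighborhood of $\gamma$. Over the remaining compact set, a partition of unity gives a smooth $\rho_y$-equivariant map to $\HH^3$ that converges to the developing map of $N$ as $y\to0$. Patch it with the map constructed above, using a fixed cut-off function and normalized convex combinations in the hyperboloid model. The patching takes place over a compact set disjoint from $\gamma$, where both maps converge smoothly to the developing map of $N$. Hence for small $y$ the result is a local diffeomorphism, and it defines the metric. All choices can be made continuously in $y$, and (2) holds.

Near $K(y)$ the function $r$ is well defined, and its small levels are closed flat tori. Their universal covers develop isometrically onto the planes $\{r\}\times\C$. Thus the end is a tube, and $\LL(\mu)=2\pi i+u$ by~\eqref{wedge}. This proves (1).

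For (3) take the common perpendicular in the model, along which the metric was not changed. Its two ends develop onto different axes, so it is not homotopic into the end.
\end{proof}

\subsection{Blow-up along Dehn fillings}

From now on $s=(1,1,1,-1)$ and $K:=K_s$. Put $Z:=(2,6,1)$ and fix $W\in\R^3$. Define
\begin{equation}\label{h}
h_j(\xi,\eta):=s_j\,(AW+\xi AZ+\eta B)_j,\qquad j=1,\dots,4.
\end{equation}
We have $AZ=(128,\,7586,\,-15454,\,9248)$.

For each large $n$ choose coprime integers $p_i,q_i$, with $q_i>0$, such that
\begin{equation}\label{slopes}
\frac{q_i^2}{n^4}\to\frac{8\pi^2d_i}{\beta_i^3Z_i},\qquad
\frac{p_i}{q_i}+\Re\tau_i^0=\frac{d_iW_i}{Z_in}+O(n^{-2}).
\end{equation}
To do so, take $q_i$ prime, which is possible since the ratio of consecutive primes tends to $1$. Then find $p_i$ by rounding, and add $1$ if the result is divisible by $q_i$. Let $M_n$ be the Dehn filling of $\bar N$ along the slopes $p_im_i+q_il_i$, and let $X_n$ be the exterior of $K$ in $M_n$.

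Shrink the polydisk of Lemma~\ref{chart} so that $\Im\tau_i>\beta_i/2$ on its closure. There the functions $-4\pi^2(p_i+q_i\tau_i)^{-2}$ and their first derivatives are $O(n^{-4})$. By the contraction principle, for large $n$ and every $u$ the equations~\eqref{fill} have exactly one solution $t=t^n(u)$ in the polydisk. It is holomorphic in $u$ and is $O(n^{-4})$. The blow-up is given by
\begin{equation}\label{yn}
u_n(\xi,\eta):=\frac{\xi}{\kappa n}+\frac{i\eta}{\nu n^5},\qquad y_n:=(u_n,\,t^n(u_n)).
\end{equation}
On any compact subset of $\R^2$ the maps $y_n$ are defined for large $n$ and tend to $0$.

\begin{proof}[Proof of Lemma~\ref{I}]
All estimates are uniform for bounded $(\xi,\eta)$. By Lemma~\ref{shape}, for $k=1,2,3$ we have $\tau_k(y_n)=\tau_k^0+d_k\xi/n+O(n^{-2})$. Together with~\eqref{slopes} this gives
\[p_k+q_k\tau_k=q_k\Big(i\beta_k+\frac{d_k(W_k+\xi Z_k)}{Z_kn}+O(n^{-2})\Big).\]
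By~\eqref{fill},
\[t_k=\frac{4\pi^2}{q_k^2\beta_k^2}\Big(1+\frac{2i\,d_k(W_k+\xi Z_k)}{\beta_kZ_kn}+O(n^{-2})\Big).\]
Hence $n^5\Im t\to W+\xi Z$, while $n^5\Im u=\eta/\nu$. The convergence to $h_j$ now follows from Lemmas~\ref{real} and~\ref{der}.

The linear parts of $h_1,h_2,h_3$ are
\[128\,\xi+512\,\eta,\qquad7586\,\xi-2551\,\eta,\qquad-15454\,\xi-2551\,\eta.\]
So $10204\,h_1+1317\,h_2+731\,h_3$ is constant. It follows that $h_1$ and $h_2$ are bounded on $\{h_1,h_2,h_3\geq0\}$. Their linear parts are independent, so this set is compact.
\end{proof}

Recall that $Q$ is a closed disk whose interior contains the origin and the set $\{h_1,\dots,h_4\geq0\}$, and that
\[U_n=\{(\xi,\eta)\in Q:\ s_j\Im\chi_j(y_n(\xi,\eta))>0\text{ for all }j\}.\]
We have $\min_jh_j<0$ on $\pt Q$. By Lemma~\ref{I}, for large $n$ the set $U_n$ misses $\pt Q$, and so it is open in $\R^2$. For $(\xi,\eta)\in U_n$ apply Lemma~\ref{realize} to $y_n(\xi,\eta)$ and fill the three boundary tori by (F4). For large $n$ this defines a continuous map
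\[\sigma_n:U_n\to\DD(X_n).\]
The structure $\sigma_n(\xi,\eta)$ has $\LL(\mu)=2\pi i+u_n(\xi,\eta)$.

\section{Proof}\label{sec:proof}

Here we deduce the theorems from Lemmas~\ref{I} and~\ref{II}. The latter is proved in the next section. We need the following values of $h=(h_1,\dots,h_4)$.
\[
\begin{array}{c|c|l}
W&h(0,0)&\\ \hline
-(1,3,3)&(2496,\ 687,\ 687,\ 3984)&\\
-(4,7,7)&(-256,\ 7868,\ 7868,\ 18496)&h(0,1)=(256,\ 5317,\ 5317,\ 15344)\\
-(1,4,4)&(4544,\ -337,\ -337,\ 3472)&h(0,-1)=(4032,\ 2214,\ 2214,\ 6624)
\end{array}
\]

\begin{proof}[Proof of Theorem~\ref{A}]
If $\nu>0$, take $W=-(4,7,7)$ and $\eta=1$. If $\nu<0$, take $W=-(1,4,4)$ and $\eta=-1$. In both cases $(0,\eta)\in U_n$ for large $n$, by Lemma~\ref{I}. By~\eqref{yn}, the structure $\sigma_n(0,\eta)$ is a cone-metric on $(M_n,K)$ with cone-angle
\[\alpha=2\pi+\frac1{|\nu|n^5}.\]
By (F6) the complement of $K$ is hyperbolic. It remains to exclude the cone-angle $2\pi$.

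Consider the character $y_n(0,0)$, for which $u=0$. For large $n$ all $\Im\chi_j$ are non-zero there. Let $s'$ be the vector of their signs and put $K':=K_{s'}$. By the table, $K'$ is obtained from $K$ by changing either the crossing $o_1$ or the two crossings $o_2,o_3$. In both cases all the changed crossings have the same sign in $K$.

Since $u=0$, we can regard $y_n(0,0)$ as a character of $\bar N\setminus K'$, with the same values of $\chi_j$ and $\tau_i$. Lemma~\ref{realize} for $s'$ and (F4) give a smooth hyperbolic metric on $M_n$ in which $K'$ is a simple closed geodesic. We use this metric to identify the universal cover of $M_n$ with $\HH^3$, viewed as a ball in $S^3$.

Let $L,L'$ be two lifts of $K'$ that pass near one lift of a changed crossing. They are close to a transversely intersecting pair, so their four endpoints are distinct. Close them up by two disjoint arcs outside the ball. The homotopy from $K'$ to $K$ given by the crossing changes lifts to a bounded homotopy from $L,L'$ to two lifts $\tilde K,\tilde K'$ of $K$. These have the same endpoints, and we close them up by the same arcs.

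During the homotopy the two curves pass through each other at least once. They do so only finitely many times, since they diverge at infinity. Each passage is a lift of one of the crossing changes, so all the passages change the linking number in the same direction. Therefore
\begin{equation}\label{lk}
{\rm lk}(\tilde K,\tilde K')\neq{\rm lk}(L,L').
\end{equation}

Now suppose that $K$ is a geodesic in some smooth hyperbolic metric on $M_n$. By Mostow rigidity there is a homeomorphism $f$ of $M_n$, homotopic to the identity, that sends $K$ to a closed geodesic of our metric. This geodesic is homotopic to $K'$, so it is $K'$. A suitable lift of $f$ moves points by a bounded distance. Hence it extends by the identity to a homeomorphism of $S^3$, which preserves the orientation. A lift of $K'$ is determined by its endpoints, so this homeomorphism sends $\tilde K,\tilde K'$ to $L,L'$. This contradicts~\eqref{lk}.
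\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $W=-(1,3,3)$. By Lemma~\ref{I}, $(0,0)\in U_n$ for large $n$. The structure $\sigma_n(0,0)$ has $\LL(\mu)=2\pi i$. So it completes to a smooth hyperbolic metric on $M_n$ in which $K$ is a simple closed geodesic.

By Lemma~\ref{II}, its connected component in $\DD(X_n)$ lies in $\sigma_n(U_n)$. All structures in this set are incomplete. By~\eqref{yn} they satisfy $|\LL(\mu)-2\pi i|=O(n^{-1})$, uniformly.

If the end contains an embedded tube of radius $R$, then every arc from the end to itself of length less than $2R$ stays in the tube, and so is homotopic into the end. Hence Lemma~\ref{realize}(3) gives
\begin{equation}\label{radius}
2R\leq\delta_j,\qquad j=1,\dots,4.
\end{equation}
By~\eqref{dist} and Lemma~\ref{I}, $\delta_j=O(n^{-5})$ uniformly on $U_n$. Finally, $\DD(X_n)$ contains the complete structure by (F6). It remains to take $M=M_n$ with $n$ large.
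\end{proof}

\section{Properness}\label{sec:proper}

In this section we prove Lemma~\ref{II}. Fix a large $n$. The point is that $\sigma_n$ is proper: at the boundary of $U_n$ the tube radius goes to zero.

\begin{proof}[Proof of Lemma~\ref{II}]
\emph{The image is open.} Let $x_0\in U_n$ and let $\sigma\in\DD(X_n)$ be close to $\sigma_n(x_0)$. Pull back the holonomy of $\sigma$ by the surjection $\pi_1(\bar N\setminus K)\to\pi_1X_n$. We get a character with coordinates $y=(u,t)$ close to $y_n(x_0)$. It kills the filling slopes, so each $t_i(p_i+q_i\tau_i)^2$ belongs to $\{-4\pi^2k^2:k\in\Z\}$. By continuity~\eqref{fill} holds, and so $t=t^n(u)$.

The map $u_n:\R^2\to\C$ is a real linear isomorphism and $U_n$ is open. Hence $y=y_n(x)$ for some $x\in U_n$ close to $x_0$. The structures $\sigma$ and $\sigma_n(x)$ are both close to $\sigma_n(x_0)$ and have the same holonomy. By (F5) they coincide.

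\emph{The image is closed.} We check that its preimage in the space of metrics with tubular boundary is closed. Let $g_k\to g_\infty$ be such metrics on $X_n$, where $g_k$ represents $\sigma_n(x_k)$. Passing to a subsequence, assume that $x_k\to x\in Q$. The holonomy of $g_\infty$ has the character $y_n(x)$, for which $\lambda$ is loxodromic. So the boundary of $g_\infty$ is not horospherical and has a radius $R\in(0,\infty)$. The radius is determined by the principal curvatures of the boundary. Hence the radii $R_k$ of $g_k$ converge to $R$.

Inequality~\eqref{radius} uses only Lemma~\ref{realize}, and it gives $\delta_j(y_n(x_k))\geq2R_k$. Thus $\delta_j(y_n(x))>0$ for all $j$. By~\eqref{dist} the non-negative numbers $s_j\Im\chi_j(y_n(x))$ are non-zero. Therefore $x\in U_n$.

It remains to see that $g_\infty$ represents $\sigma_n(x)$. Extend each $g_k$ by its tube. The extension is isometric, by a map isotopic to the identity, to the metric constructed for $x_k$ in Section~\ref{sec:blowup}. These isometries preserve the distance $r$ to the end. Cut both sequences along one small level of $r$. We get two sequences of compact Riemannian manifolds. They converge smoothly, the first to a truncation of the extension of $g_\infty$ and the second to a truncation of $\sigma_n(x)$. By the Arzel\`a--Ascoli theorem, a subsequence of the isometries converges to an isometry between the limits. It is isotopic to the identity and extends over the tubes.
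\end{proof}

\appendix
\section{Derivatives of the crossing functions}\label{app}

Here we prove Lemma~\ref{der}.

\subsection{The derivatives in $t$}\label{app:t}

For $u=0$ the functions $\chi_j$ depend only on the restriction of the representation to $\pi_1P$. Lift the images of $a,b,c$ to matrices close to those of Section~\ref{sec:geod}, and denote these by the same letters. Then $abc=-1$. Their traces $x_1,x_2,x_3$ satisfy $x_i=2+t_i/4+O(t_i^2)$. Put
\[a':=-cb,\qquad\Delta:=x_1^2+x_2^2+x_3^2+x_1x_2x_3-4,\qquad f:=x_1x_2+x_3.\]
The trace identities in ${\rm SL}(2,\C)$ give
\[\tr a'=x_1,\qquad\tr(aa')=\Delta+2,\qquad\tr(a^2c)=-f,\qquad T:=\tr g=x_1(\Delta+1).\]

If $\tr(\alpha\beta)=\pm T$, then the oriented axes $L,L'$ of $\alpha\beta$ and $\beta\alpha$ satisfy
\[\la k_L,k_{L'}\ra=1-2\,\frac{\tr[\alpha,\beta]-2}{T^2-4}.\]
This follows by pairing the traceless parts of the two matrices. Recall also that
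\[\tr[\alpha,\beta]=\tr^2\alpha+\tr^2\beta+\tr^2(\alpha\beta)-\tr\alpha\,\tr\beta\,\tr(\alpha\beta)-2.\]

The lines $C_4,C_0,C_{-4},D_0$ are the axes of $a^2cb$, $acba$, $cba^2$, $ba^2c$. So the double points $o_1,\dots,o_4$ correspond to the pairs $(\alpha,\beta)=(a^2,a')$, $(a^2c,b)$, $(c,ba^2)$, $(a,aa')$. With
\[E:=\Delta(\Delta+4-x_1^2),\qquad G:=fx_2T-f^2-x_2^2\]
we obtain
\[\chi_1=1-\frac{2x_1^2E}{T^2-4},\qquad\chi_2=-1+\frac{2G}{T^2-4},\qquad\chi_4=1-\frac{2E}{T^2-4}.\]
The function $\chi_3$ is obtained from $\chi_2$ by exchanging $x_2$ and $x_3$. The values and gradients at $(2,2,2)$ are as follows.
\[
\begin{array}{c|c|c}
&\text{value}&\text{gradient}\\ \hline
T&34&(33,\ 16,\ 16)\\
T^2-4&1152&(2244,\ 1088,\ 1088)\\
E&256&(192,\ 256,\ 256)\\
x_1^2E&1024&(1792,\ 1024,\ 1024)\\
G&368&(508,\ 504,\ 248)
\end{array}
\]
The quotient rule gives $\pt\chi/\pt x=A/10368$. Hence $\pt\chi/\pt t=A/41472$.

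\subsection{The derivative in $u$}

Name the sides of $P$ so that $C_4$ passes over $C_{-4}$ at $o_1$. The pairs of tangent vectors to $(C_4,C_{-4})$, $(D_0,C_4)$, $(C_{-4},D_0)$ at $o_1,o_2,o_3$ are oriented clockwise. The pair for $(C_0,C_4)$ at $o_4$ is oriented counterclockwise. Since $s=(1,1,1,-1)$, in each of these four pairs the first line passes over the second.

Restrict $\rho=\rho_{(u,0)}$ to the manifold $X_P$ from Lemma~\ref{real}. Since $t=0$, we can conjugate so that $\rho$ is constant on the fundamental group of the top copy of $P$. Lift the diagram of $K$ to the universal cover of $P$ and cut it at the undercrossings. Joining an arc $e$ vertically to the top surface determines a meridian $\mu_e$ and a longitude. Let $k_e$ be the unit translation along the axis of this longitude. Then $\rho(\mu_e)=\exp(uk_e)$, and the map $e\mapsto k_e$ is $\pi_1P$-equivariant.

Suppose that $e'$ follows $e$ after passing under $e''$. The crossing function there is $\la k_e,k_{e''}\ra$. The Wirtinger relation says that $k_{e'}={\rm Ad}\exp(\pm uk_{e''})\,k_e$, where the sign depends on the side from which $e''$ crosses. Differentiating at $u=0$, we get
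\begin{equation}\label{jump}
\dot k_{e'}=\dot k_e+[\pm k_{e''},k_e].
\end{equation}
At all crossings $\pm k_{e''}$ points to the same side of $e$. So the brackets in~\eqref{jump} are infinitesimal rotations around the crossing points, all in the same sense. Thus they are definite quadratic polynomials, all of one sign.

Denote the field $\sqrt{72}\,k_L$ by the same letter as the line $L$. Then
\[C_4=(-1,8,2),\qquad C_0=(-1,0,18),\qquad C_{-4}=(-1,-8,2),\qquad D_0=(2,0,-9).\]
For the two fields $F,H$ meeting at $o_j$, let $J_j$ be the positive one of the polynomials $\pm(FH'-F'H)$:
\[J_1=(16,0,32),\quad J_2=(16,-10,72),\quad J_3=(16,10,72),\quad J_4=(8,-32,144).\]
The pull-backs of a field by the generators are
\begin{align*}
a^*F&=(F_2,\ 8F_2+F_1,\ 16F_2+4F_1+F_0),\\
b^*F&=(4F_2-2F_1+F_0,\ 4F_2-F_1,\ F_2),\\
c^*F&=(F_0,\ -F_1-4F_0,\ F_2+2F_1+4F_0).
\end{align*}

We follow the knot once around. On $C_4$ it passes over $o_1$ and then under $o_2$ and $o_4$. After applying $a^{-2}$ we are on $C_{-4}$, where it passes over $a^{-1}o_4$ and $o_3$ and then under $o_1$. After applying $c^{-1}$ we are on $D_0$, where it passes over $o_2$ and under $o_3$. Then $b^{-1}$ returns us to the initial arc.

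Consider the arc of $C_4$ that passes over $o_1$, the next arc of $C_4$, the arc of $C_{-4}$ that passes over $o_3$ and the arc of $D_0$ that passes over $o_2$. Let $V_1,\dots,V_4$ be their derivatives $\dot k_e$, multiplied by a common non-zero real constant chosen so that~\eqref{jump} reads
\[V_2=V_1+72J_2,\quad V_3=(a^2)^*(V_2+72J_4),\quad V_4=c^*(V_3+72J_1),\quad V_1=b^*(V_4+72J_3).\]
Also $\la V_1,C_4\ra=0$, because the fields $k_e$ have unit norm.

This system has at most one solution. Indeed, the difference of two values of $V_1$ is invariant under $g$, hence proportional to $C_4$, and it is also orthogonal to $C_4$. Substitution shows that the solution is
\begin{align*}
V_1&=(-1531,-928,650),&V_2&=(-379,-1648,5834),\\
V_3&=(197,-800,-2806),&V_4&=(-502,2808,-2259).
\end{align*}
The arc of $C_0$ that passes over $o_4$ has the derivative
\[V_5:=a^*(V_2+72J_4)=(197,-2376,3546).\]
Up to a common non-zero real factor, the numbers $\pt_u\chi_1(0),\dots,\pt_u\chi_4(0)$ are therefore
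\begin{align*}
\la V_1,C_{-4}\ra+\la V_3,C_4\ra&=14848-12800=2048,\\
\la V_1,D_0\ra+\la V_4,C_4\ra&=-30158+19954=-10204,\\
\la V_3,D_0\ra+\la V_4,C_{-4}\ra&=14770-24974=-10204,\\
\la V_2,C_0\ra+\la V_5,C_4\ra&=25312-12704=12608.
\end{align*}
This vector is $4B$, which proves Lemma~\ref{der}.\qed

\end{document}
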